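# Truthful Combinatorial Auctions Beyond the VCG Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

Nisan and Ronen proved that a truthful combinatorial auction with VCG payments must optimize exactly over a fixed range of allocations. With $m$ items, general valuations and polynomial communication, the best approximation ratio of such a mechanism is $\Theta(m/\log m)$. No deterministic truthful mechanism was known to do better, and it has been conjectured that none does.

The first part of this paper extends the characterization of Nisan and Ronen to every problem with finitely many outcomes and convex type spaces, including bounded ones. The second part refutes the conjecture. We construct a deterministic, truthful, individually rational mechanism for $n$ agents that uses polynomial communication and has ratio $O(m^{13/14}\log^{2/7}(mn))$. It uses the reports of some agents to encode an allocation for others.

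## 1. Introduction

In a combinatorial auction, $m$ items are divided among $n$ agents who have private values for bundles. The VCG mechanism is truthful and maximizes welfare, but it needs exponential communication. One can instead apply the VCG payment formula to an approximation algorithm. The result is called a *VCG-based* mechanism.

The main theorem of Nisan and Ronen (2007) says that such a mechanism is truthful only if, ties aside, it maximizes welfare exactly over its own range. They concluded that one must either accept a restricted range or find new techniques, and they noted that such techniques might not exist. This paper determines how widely their theorem holds, and then shows that the techniques do exist.

### 1.1 The Reach of the Barrier

The proof of Nisan and Ronen gives agents arbitrarily large values, and they ask whether the theorem survives when valuations are bounded. Dobzinski and Nisan (2011) treated further classes of valuations, including submodular ones. We show that neither large values nor the structure of an auction is needed.

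**Theorem A.** *If there are finitely many outcomes and each agent's type space is convex, then a truthful VCG-based mechanism attains, on every profile, the maximum welfare over a fixed set of outcomes.*

The cost of a fixed range is now known exactly. Following Holzman et al. (2004), Dobzinski and Nisan (2011) and Daniely, Schapira and Shahaf (2015), Qiu and Weinberg (2024) showed that the best ratio with polynomial communication is $\Theta(m/\log m)$. Without incentives, the best ratio is about $\sqrt m$ (Nisan & Segal, 2006).

The natural strengthening of the Nisan–Ronen theorem is that *every* deterministic truthful mechanism obeys the same bound. This conjecture is recorded by Qiu and Weinberg (2024) and by Ron et al. (2024). The ratio $O(m/\log m)$ is still reported as the best known by Qiu (2026).

### 1.2 The Ladder Mechanism

Our main result is that the conjecture is false.

**Theorem B.** *For general monotone valuations there is a deterministic truthful mechanism with polynomial communication and approximation ratio*
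$$O\big(m^{13/14}\log^{2/7}(mn)\big).$$
*It is individually rational and never pays an agent. Moreover, the ratio $O(m^{17/18})$ is achievable with these properties for every $n$.*

Truthfulness has its usual meaning here: truth-telling is dominant in the direct mechanism, and a protocol computes the outcome. Following the protocol is therefore an ex-post equilibrium. If it must instead be a dominant strategy in the protocol itself, no ratio $m^{1-\varepsilon}$ is possible (Dobzinski, Ron, & Vondrák, 2022), and the exact bound is $\Theta(m/\log m)$ (Qiu, 2026). Theorem B thus also separates these two notions polynomially. Our agents answer queries that may be computationally hard, so there is no conflict with the hardness results of Daniely et al. (2015).

Two ingredients are borrowed. Combining a sequential fixed-price sale with an auction of all the items is the basis of the randomized mechanism of Dobzinski, Nisan and Schapira (2006). Using the other agents' reports in place of random coins goes back to Aggarwal et al. (2005), in the setting of digital goods. To our knowledge, encoding an allocation by the groups of agents that remain unserved is new.

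## 2. Preliminaries

### 2.1 Mechanisms

There are $n$ agents and a finite set $O$ of outcomes. Agent $i$ has a private type $v^i\in V^i\subseteq\mathbb R^O$ and quasi-linear utility. The welfare of an outcome is $g(v,o)=\sum_i v^i(o)$. A mechanism maps reports $w$ to an outcome $k(w)$ and to payments. It is *truthful* if reporting $v^i$ maximizes the utility of $i$, whatever the others report.

**Definition 1 (VCG-based mechanism).** A mechanism is *VCG-based* if it pays each agent $i$ the amount $\sum_{j\ne i}w^j(k(w))+h^i(w^{-i})$ for some function $h^i$. The utility of $i$ is then $g((v^i,w^{-i}),k(w))+h^i(w^{-i})$.

A mechanism is *maximal in range* if it always maximizes welfare over the set of its possible outcomes.

### 2.2 Combinatorial Auctions

The outcomes are allocations of disjoint bundles from a set $M$ of $m$ items. Each $v^i:2^M\to\mathbb R_{\ge0}$ is monotone, with $v^i(\emptyset)=0$. A mechanism has *ratio* $\alpha$ if its welfare is always at least $1/\alpha$ of the optimum. It uses *polynomial communication* if a protocol computes its allocation and payments with a number of bits polynomial in $n$, $m$ and the length of a single value.

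**Theorem 2.1 (Qiu & Weinberg, 2024).** *For $\gamma=\Omega(\log m)$ and $\gamma\le m$, the best ratio of a maximal-in-range mechanism with $2^{\gamma}$ communication is $\Theta(m/\gamma)$. The upper bound is attained with $2^{O(\gamma)}$ value queries to each agent.*

## 3. Limitations of VCG-based Mechanisms on Convex Domains

**Notation:** Let $V=\prod_iV^i$. A profile $v$ is *generic* if $g(v,x)\ne g(v,y)$ whenever $g(\cdot,x)$ and $g(\cdot,y)$ are different functions on $V$.

The following is the precise form of Theorem A. Its local-to-global argument is in the spirit of Saks and Yu (2005).

**Theorem 3.1.** *Let every $V^i$ be convex, and let a VCG-based mechanism with output function $k$ be truthful. Let $\mathcal O$ be the range of $k$ on generic profiles. Then $g(v,k(v))=\max_{o\in\mathcal O}g(v,o)$ for every $v\in V$.*

**Proof:** Put $F(v)=g(v,k(v))$. Truthfulness gives $F(v)=\max_{w^i}g(v,k(w^i,v^{-i}))$. So $F$ is convex and 1-Lipschitz (in the maximum norm) in each $v^i$ separately. In particular it is continuous.

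Work in the affine hull of $V$. The non-generic profiles lie on finitely many hyperplanes, which cut the interior of $V$ into cells. Distinct welfare functions do not meet inside a cell, so by continuity $F$ equals a single one of them on each cell.

Consider a segment in the interior of $V$ that has generic endpoints and crosses the hyperplanes one at a time. Suppose $F$ changes from $\ell$ to $\ell'\ne\ell$ at a crossing point $z$. Near $z$, $F$ is either $\max(\ell,\ell')$ or $\min(\ell,\ell')$. Since $V$ is a product, $\ell-\ell'$ is non-constant on some line through $z$ along which only one agent's type moves. As $F$ is convex on that line, it is the maximum. Hence $F$ is convex on the segment. Such segments are dense, so $F$ is convex on $V$.

If $w$ is generic, then $F=g(\cdot,k(w))$ near $w$, and convexity gives $F\ge g(\cdot,k(w))$ on all of $V$. Thus $F\ge\max_{o\in\mathcal O}g(\cdot,o)$. The reverse inequality holds at generic profiles, and hence everywhere. ∎

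**Remarks** Monotone valuations with values in $[0,1]$ form a convex set, so the theorem answers the question of Nisan and Ronen about bounded valuations. In an auction, an arbitrarily small additive perturbation makes a profile generic. The lower bound of Theorem 2.1 therefore applies to all truthful VCG-based mechanisms.

## 4. The Ladder Mechanism

When many agents want small disjoint bundles, selling bundles one by one at a fixed fee is much better than selling $M$ whole. However, every agent must also be able to buy $M$ at some price. Whether it prefers $M$ to a small bundle depends on what the earlier agents left, so they can be served safely only if it is far from buying $M$. If it is close, they are turned away. It may then buy a cheap bundle after all, and almost no welfare remains.

This problem disappears if each agent is confined to a fixed bundle of its own, since we can then run VCG between that allocation and the sale of $M$. But the bundles must be fixed independently of their recipients' reports. We therefore let other agents spell them out.

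We encode a good allocation as a binary word and assign two groups of agents to each position. The group that agrees with the word is never served. The other group is served sequentially. Either one of the served groups has enough demand to supply the welfare, or all of them have visibly dropped out. In the second case the word can be read from the groups that remain.

We call this structure a *ladder*. A second ladder covers one boundary case of the first, and a preliminary scan finds the fee.

### 4.1 Ladders

**Notation:** Fix a power of two $s$ with $2\le s<m$, and let $r=s^2$. A bundle is *small* if it is non-empty and has at most $s$ items. A *draft* consists of $r$ agents, its *members*, together with disjoint small bundles $R_i$ for them. There are at most $(nm^s)^r$ drafts. Put
$$L=\lceil r\log_2(nm^s)\rceil+1,\qquad \Theta=(2L+3)rs,\qquad N=4L+2 .$$
Fix an injective encoding of the drafts by words of even weight in $\{0,1\}^L$.

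Let $t_i=v^i(M)$. The *rank* of $i$ is $\lfloor\log_2t_i\rfloor$, or $-\infty$ if $t_i=0$. Relative to a *scale* $\tau$, an agent is *rich* if its rank exceeds $\tau$, and *poor* otherwise. An integer scale determines a fee and a target,
$$\pi=2^\tau/s,\qquad T=s2^\tau=r\pi .$$
Every agent with $t_i\ge T$ is rich.

Agents are always listed in increasing order of index, and unspecified ties are broken by fixed rules. In the *greedy procedure* on a list, each agent in turn takes a small bundle worth at least $\pi$ to it and disjoint from those already taken, if there is one. A list is *heavy* if the greedy procedure on some interval of it produces at least $\Theta$ bundles. A list that has a heavy interval is itself heavy.

**Definition 2 (parts).** A *part* is a list of agents.

- It is *full* if its longest prefix of poor agents splits into two heavy intervals.
- An agent of the part is *early* if the agents before it in the part are all poor and do not form a heavy list.
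- An early agent is *secure* if the agents after it, up to but excluding the next rich agent (or to the end of the part), form a heavy list.

Being early or secure does not depend on the agent's own type.

**Lemma 4.1.**

(a) *In a full part, the early agents are poor and secure, and they form a heavy list.*

(b) *A part with a rich early agent is not full.*

(c) *Suppose the greedy procedure on a list produces $q$ bundles. Then at most $q(s+1)$ agents of the list can be given disjoint small bundles worth at least $\pi$ each.*

**Proof:** In (a), the early agents form the shortest heavy prefix, and the second heavy interval follows it. In (b), the poor prefix is not heavy. In (c), each such agent either took a bundle in the greedy procedure, or its bundle contains one of the at most $qs$ items taken. ∎

**Definition 3 (ladder).** A *ladder* consists of parts $P_{1,0},P_{1,1},\dots,P_{L,0},P_{L,1}$, followed by a list called its *pool*. A word $w$ is *supported* if every $P_{b,w_b}$ is full. The *greedy draft* consists of the first $r$ bundles produced by the greedy procedure on the longest poor prefix of the pool, if there are that many.

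The ladder has at most one draft, determined as follows.

1. Suppose at most one position $b$ has both parts full. Then at most one word of even weight is supported. If this word exists and encodes a draft whose members lie in the pool, that is the ladder's draft.
2. Otherwise, the ladder's draft is the greedy draft, provided that it exists and its word is supported.

The ladder is *valid* if it has a draft whose members satisfy
$$\sum_i v^i(R_i)\ge T\qquad\text{or}\qquad\max_i t_i\ge T. \tag{1}$$

In a valid ladder with word $w$, the parts $P_{b,1-w_b}$ are *open*. The ladder is *canonical* if its draft is the greedy draft, *clean* if no open part is full, and *stuck* if it is neither.

A greedy draft always satisfies (1). A valid ladder that is not canonical has at most one full open part.

### 4.2 The Scan

The scan removes agents from a list $U$, which initially contains everyone. It maintains a set of *contenders*, some of which may be *hidden*. Each round uses as its scale $\tau$ the second largest rank among the contenders that are not hidden, or $-\infty$ if there are fewer than two.

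If $\tau=-\infty$ or $|U|<N$, the round removes the first agent of $U$. Otherwise the round is an *attempt*. It splits $U$ into $N$ intervals whose sizes differ by at most one. The first $2L+1$ form ladder 1, and the rest form ladder 2.

**Failure** (some ladder is not valid). Remove:

- from each part, the shortest prefix that ends in a rich agent or splits into two heavy intervals;
- from each pool, the shortest prefix that ends in a rich agent or on which the greedy procedure produces $r$ bundles;
- the members of the ladders' drafts.

**Success** (both ladders are valid). Remove:

- from each part, the prefix ending at the first rich agent that is not early;
- from each pool, the prefix ending at the first rich agent that is not a member;
- the members of both drafts.

After a success, the members and the rich early agents of this attempt become hidden, and all previously hidden agents cease to be hidden.

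Whenever a specified prefix does not exist, the whole interval is removed. In every round, each removed rich agent becomes a contender, except for members with $t_i<T$.

The scan ends when $U$ is empty. Its last successful attempt, if there is one, is the *plan*. The *leader* is the contender of highest rank, with ties going to the higher index.

The scale never decreases. Also, a round is unaffected by the type of any agent that remains in $U$ after it.

**Definition 4 (view).** The *view* of agent $j$ is the scan with $v^j$ replaced by a fictitious type of infinite rank. This type is rich at every scale and satisfies $t_j\ge T$ for every $T$.

The view of $j$ depends only on $v^{-j}$. We say that it *agrees* with the actual scan if the two remove the same agents in each round, have the same contenders apart from $j$, and end with the same plan and drafts.

**Lemma 4.2 (stability).** *The view of $j$ agrees with the actual scan if one of the following holds in either of the two scans.*

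(i) *The actual rank of $j$ would make it a contender and the leader.*

(ii) *$j$ is a secure agent in an open part of the plan, and its ladder is canonical or has no other full open part.*

(iii) *$j$ is an early agent in a part of the plan, and its actual type is rich at that scale.*

(iv) *$j$ is a member of a clean ladder of the plan, and the actual types of the members satisfy (1).*

*In these cases the plan has the same full parts, early and secure agents, and canonical ladders in both scans, with two exceptions. In (ii), the part of $j$ may differ in fullness and in the status of its other agents. In (iv), the ladder of $j$ may be canonical in only one scan.*

**Proof:** The rounds before the one that removes $j$ are identical. Consider that round.

In cases (i) and (iii), $j$ is rich in both scans, and if it is a member then $t_j\ge T$ in both. The round uses nothing else about its type.

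In case (ii), the only part whose fullness can change is open, so the word remains supported. If at most one open part is now full, rule 1 of Definition 3 returns the same draft. Otherwise the ladder was canonical, and rule 2 returns the same draft. Condition (1) does not involve $j$. Now let $y$ be the first rich agent of the part other than $j$, if there is one. Since $j$ is secure, $y$ comes after $j$ and a heavy interval separates them. So $y$ is not early in either scan, and the removed prefix ends at $y$ in both. If there is no such $y$, the whole part is removed in both.

In case (iv), rule 1 returns the same draft, and (1) holds in both scans. The removed agents do not depend on the types of the members.

We treat the later rounds by induction. In case (i), $j$ has the largest rank among the contenders in both scans, so its exact rank never affects the second largest. In the other cases, $j$ is hidden or is not a contender. This remains true, because no later attempt succeeds. The later scales, and hence the later rounds, are therefore the same. ∎

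### 4.3 The Mechanism

The following notions apply to any scan that has a plan. From here on, $\pi$ and $T$ refer to the plan unless another attempt is specified.

**Definition 5 (claims).** Go through the open parts of ladder 2 and then those of ladder 1, visiting the early agents in order. If fewer than $r$ claims have been made in its part, an agent is *offered* all small bundles that are disjoint from the bundles of both drafts and from all earlier claims. It *claims* its most valuable offered bundle, provided that the value is at least $\pi$. A fictitious type claims nothing.

A claim is only a reservation. It need not lead to a sale.

**Lemma 4.3.** *Every full open part makes $r$ claims.*

**Proof:** By Lemma 4.1(a), $\Theta$ early agents of the part have disjoint small bundles worth at least $\pi$ to them. The drafts and all the claims together contain at most $(2L+2)rs$ items. If the part made fewer than $r$ claims, each of these agents would either make a claim or have a bundle containing one of those items. This would give $\Theta<r+(2L+2)rs\le\Theta$. ∎

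**Notation:**

- An agent is *big* if it is a contender with $t_i\ge T$.
- A *climber* of ladder $a$ is a secure agent in an open part of that ladder, such that no earlier open part of the ladder is full.
- $B_a$ is the set of big climbers of ladder $a$ with $t_i<2T$. Put $C_1=B_1$ and $C_2=B_1\cup B_2$.
- An agent $i\in B_a$ is *calm* if it claims a bundle $S$ with $v^i(S)-\pi\ge t_i-T$.
- Ladder 1 is always *in force*. Ladder 2 is in force if ladder 1 is stuck and $B_1\ne\emptyset$.

**Definition 6 (roles).** Agent $j$ is:

- a **shopper** if it is a climber of a ladder $a$ in force that is canonical or has no full open part other than $j$'s, every other big agent lies in $C_a$, and those in $B_a$ are calm and precede $j$;
- a **bidder** if it is a member of a clean ladder $a$ in force, every big agent that is not a member of this ladder lies in $C_a$, and those in $B_a$ are calm;
- **shielded** if it is a rich climber of a stuck ladder $a$ in force, and every other big agent lies in $C_a$;
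- a **fallback** if it is a rich climber of ladder 1, both ladders are stuck, every other big agent lies in $C_2$, those in $B_1$ precede $j$, and some agent of $B_2$ is not calm.

By Lemma 4.1(b), the ladder of a rich shopper is not stuck. It follows that the roles are mutually exclusive.

The *members' auction* of a ladder chooses an alternative of largest value among:

- its draft, of value $\sum_iv^i(R_i)$;
- giving $M$ to a member $i$, of value $t_i$;
- no sale, which the seller values at $T$.

No sale loses all ties, so the auction sells exactly when (1) holds. It charges the usual VCG (Clarke) prices, counting the seller's value.

Let $p_j$ be the least power of two such that $t_j=p_j$ would make $j$ a contender and the leader in its view. If every positive value would do so, put $p_j=0$.

**The ladder mechanism.** For each agent $j$, compute its view and its role in that view. Then treat it as follows, taking $T=0$ if the view has no plan.

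| Role of $j$ in its view | Options of $j$ |
|---|---|
| shopper | any offered bundle for $\pi$, or $M$ for $T$ |
| bidder | its result in the members' auction |
| fallback | $M$ for $T$ |
| shielded | $M$ for $\max(p_j,2T)$ |
| none | $M$ for $\max(p_j,T)$ |

A shopper buys its claim $S$ if it has one and $v^j(S)-\pi\ge t_j-T$. In all other cases, an agent that is not a bidder buys $M$ exactly when $t_j$ is positive and at least its price.

### 4.4 Truthfulness and Feasibility

**Proposition 4.4.** *The mechanism is truthful and individually rational, never pays an agent, and uses polynomial communication.*

**Proof:** The role of $j$, its offered bundles and its prices depend only on $v^{-j}$. An agent that is not a bidder receives a best option from its menu, which includes buying nothing. A bidder takes part in a VCG auction with Clarke prices whose alternatives are determined by $v^{-j}$. This gives the first three properties.

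There are $n$ views, each with at most $n$ rounds. Each round needs polynomially many runs of the greedy procedure. These runs, the claims and the auctions use only two queries: the value of a given bundle, and the most valuable small bundle within a given set. ∎

The agents are treated according to different views, so we must still show that no item is sold twice. The next lemma lets us reason within the actual scan alone.

**Lemma 4.5 (consistency).**

(a) *If $j$ is the leader or receives an item, its view agrees with the actual scan, and it has the same role (or none) in both.*

(b) *The same holds if $j$ is a shopper, bidder or fallback in the actual scan.*

*In both cases a shopper is offered the same bundles in the two scans. Also, the leader has $t_j\ge p_j$, and an agent that buys $M$ while shielded or without a role is the leader.*

**Proof:** Apply Lemma 4.2 as follows.

- Use (ii) for a shopper in either scan.
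- Use (iv) for a bidder in the actual scan. Use it also for a bidder in its view that receives an item, since the auction then sells and (1) holds.
- Use (iii) for a fallback in the actual scan. Use it also for a fallback in its view that buys, since then $t_j\ge T$.
- Use (i) for the leader, and for any other buyer, since such a buyer has $t_j\ge p_j$.

The role of $j$ and its offers never involve a claim made after $j$'s turn. For a fallback, this is because ladder 2 makes its claims first. For a climber of ladder 2, it is because $B_1$ is defined without reference to claims.

It remains to check the two exceptions in Lemma 4.2. The conditions for a shopper do not use the fullness of its own part, and the other big agents that they allow lie in earlier parts. The conditions for a bidder use neither the types of its ladder's members nor whether that ladder is canonical. So neither exception affects the role. ∎

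**Proposition 4.6.** *The bundles allocated by the mechanism are disjoint.*

**Proof:** We work in the actual scan. If it has no plan, only the leader can buy. So assume that there is a plan.

If nobody receives $M$, then shoppers receive their claims and bidders receive their draft bundles. At most one ladder has bidders, because ladder 2 is in force only if ladder 1 is not clean. These bundles are disjoint by Definition 5.

Now suppose that $c$ receives $M$, so that $c$ is big, and that some $j\ne c$ also receives an item.

*Case 1: $j$ is a shopper or bidder of ladder $a$.* The two agents cannot be bidders in the same auction. The role of $j$ therefore gives $c\in C_a$, and $c$ is calm if $c\in B_a$. In particular $t_c<2T$, so $c$ is not shielded. It is a climber, so it is not a bidder. Three possibilities remain.

- *$c$ is a shopper.* It chose $M$, so it is not calm. Hence $a=2$ and $c\in B_1$. Since ladder 2 is in force, ladder 1 is stuck. This is impossible for the ladder of a rich shopper.

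- *$c$ is a fallback.* Some $d\in B_2$ is not calm. If $d\ne j$, this contradicts the role of $j$. If $d=j$, then $j$ is a rich shopper of the stuck ladder 2, which is impossible.

- *$c$ has no role, and so is the leader.* A big shopper $j$, or a big member of ladder $a$, would have a higher index than $c$ and at least its rank. So neither exists. Hence all big agents lie in $C_a$, those in $B_a$ are calm, and $c$ is the last big agent. If $c\in B_a$, then $c$ is shielded when ladder $a$ is stuck and is a shopper otherwise. If $a=2$ and $c\in B_1$, then $B_2$ is empty and ladder 1 is stuck, so $c$ is shielded. In each case $c$ has a role, a contradiction.

*Case 2: $j$ is neither a shopper nor a bidder.* Then $j$ also receives $M$. By symmetry and Case 1, $c$ is neither a shopper nor a bidder. So each of the two is a fallback or the leader. They cannot both be fallbacks, since each would precede the other.

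Say that $c$ is a fallback and $j$ is the leader. Then $j\in C_2$, so $t_j<2T$. Since the rank of $c$ is at most that of $j$, we have $c\in B_1$, and ladder 2 is in force. As $B_2$ is non-empty, the leader $j$ lies in $B_2$. So $j$ is shielded and does not buy, a contradiction. ∎

### 4.5 The Approximation Ratio

**Notation:** Let $W$ be the welfare of the mechanism. If there is no contender, all valuations are zero. Otherwise let $t^*=2^{\rho}$, where $\rho$ is the rank of the leader. Every scale satisfies $2^\tau\le t^*$. We continue to work in the actual scan, using Lemma 4.5.

**Lemma 4.7.** *Suppose that ladder $a$ is in force, all big agents lie in $C_a$, and all agents of $B_a$ are calm. Then $W\ge T$.*

**Proof:** If the ladder is clean, its members are bidders, and their auction yields welfare at least $T$ by (1).

Otherwise let $P$ be its first full open part. The early agents of $P$ are poor climbers, and all agents of $B_a$ precede them. The ladder is canonical or has no other full open part, so these agents are shoppers. By Lemma 4.3, $r$ of them make claims. They have $t_i<T$, so they buy their claims, and $W\ge r\pi=T$. ∎

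**Lemma 4.8.** *We have $W\ge t^*/2$. If there is a plan, then also $W\ge T$.*

**Proof:** Without a plan, the leader buys $M$. If there is a plan and no big agent, then $t^*<T$, and Lemma 4.7 applies with $a=1$.

So suppose that the leader $h$ is big. If $h$ receives $M$ or is a bidder, then $W\ge t_h$ and we are done. Otherwise $h$ is a shopper or is shielded, since in any other case it would buy $M$.

If $t_h\ge2T$, a shielded leader would also buy $M$. So $h$ is a shopper, and its value is at least $t_h-T\ge\max(T,t_h/2)$.

If $t_h<2T$, then $t^*=T$, and it suffices to show that $W\ge T$. There are three cases.

- If $h$ is a shopper, it is calm, and Lemma 4.7 applies to its ladder.
- If $h$ is shielded in ladder 1, then ladder 2 is in force and $B_2$ is empty. Lemma 4.7 applies with $a=2$.
- If $h$ is shielded in ladder 2, then either all of $B_2$ is calm and Lemma 4.7 applies, or the last agent of $B_1$ is a fallback and buys $M$. ∎

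It remains to bound the optimum. The point is that a failed attempt discards little welfare, and that few attempts take place at high scales.

**Lemma 4.9.** *Let $\sigma$ be the sum of $2^\tau$ over all attempts. Then $\sigma=O(N\log n)\,t^*$.*

**Proof:** We claim that every attempt either removes a whole interval or creates a contender that is never hidden.

For a success, this follows from the removal rule for parts. For a failure, note that if all parts were full and both pools had greedy drafts, both ladders would be valid. So either some part is not full, or all parts are full and some pool has no greedy draft and hence no members. The prefix removed from that interval is the whole interval, or it ends in a rich agent that is not a member. This proves the claim.

Removing a whole interval shrinks $U$ by at least a $1/(2N)$ fraction. This happens $O(N\log n)$ times. At any one scale, at most two attempts create a contender that is never hidden, because the scale then rises. These attempts contribute a geometric sum of at most $4t^*$. ∎

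**Lemma 4.10.** *The optimal welfare is $O(m/s+N^2\Theta s\log n)\,W$.*

**Proof:** Fix an optimal allocation. Classify the agents by how they were removed, and bound the contribution of each class.

1. *Contenders.* A round creates at most $K=8L+2r+2$ contenders, and at most $K$ are hidden at any time. Fix a rank, and consider the last round that creates a contender of that rank. Its scale is below that rank, so at its start at most one such contender was not hidden. There are thus at most $2K+1$ contenders of each rank. They contribute $O(K)\,t^*$ in total.

2. *Members that are not contenders.* An attempt at scale $\tau$ removes at most $2r$ of them, each with $t_i<s2^\tau$. They contribute at most $2rs\sigma$.

3. *Poor agents removed outside attempts.* Those removed at scale $-\infty$ have value zero. There are fewer than $N$ others, each with $t_i<2t^*$.

4. *Poor agents removed in successful attempts.* The scale never decreases, so each has $t_i<2T/s$, where $T$ is the target of the plan. At most $m$ of them receive items, so they contribute at most $2mT/s$.

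5. *Poor non-members removed in failed attempts.* Those that receive more than $s$ items contribute at most $2t^*m/s$. Those whose bundle is worth less than the fee of their attempt contribute at most $t^*m/s$.

   The rest receive disjoint small bundles worth at least the fee. The prefix removed from a part is covered by two intervals that are not heavy and two further agents. On the poor agents of the prefix removed from a pool, the greedy procedure produces at most $r$ bundles. By Lemma 4.1(c), one attempt therefore removes $O(N\Theta s)$ of these agents, each with $t_i<2^{\tau+1}$. They contribute $O(N\Theta s)\,\sigma$.

Adding the five bounds and applying Lemmas 4.8 and 4.9 gives the result. ∎

**Proof of Theorem B:** By Propositions 4.4 and 4.6, only the ratio remains. We have $N=O(L)$, $\Theta=O(Ls^3)$ and $L=O(s^3\log(mn))$. Lemma 4.10 gives the ratio
$$O\big(m/s+s^{13}\log^4(mn)\big).$$
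Let $s$ be the largest power of two not exceeding $(m/\log^4(mn))^{1/14}$. The ratio is then $O(m^{13/14}\log^{2/7}(mn))$. If this choice gives $s<2$, a second-price auction for $M$ has ratio at most $m$, which is within the same bound.

If $\log n\le m^{1/18}$, the bound is $O(m^{17/18})$. Otherwise use the mechanism of Theorem 2.1, with Clarke prices and $\gamma=\min(m,\log n)$. Its communication is polynomial in $n$ and $m$, and its ratio is again $O(m^{17/18})$. ∎

## 5. Conclusion and Future Research

The restriction that Nisan and Ronen found for VCG payments holds on every convex domain with finitely many outcomes. The resulting bound on welfare does not extend to all truthful mechanisms. For general valuations, a deterministic truthful mechanism can beat every maximal-in-range mechanism by a polynomial factor, with polynomial communication.

We have not determined the optimal ratio. It lies between roughly $m^{1/2}$ and $m^{13/14}$ for polynomially many agents, and we do not expect our exponent to be tight. The main remaining question is whether a deterministic truthful mechanism can reach $O(\sqrt m)$.

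Our construction also gives no improvement for submodular or subadditive valuations, where the best known deterministic ratio is $O(\sqrt{m/\log m})$ (Qiu & Weinberg, 2024). A ladder needs many more agents than there are bits in the allocation it encodes. This fails when about $\sqrt m$ agents each want about $\sqrt m$ items, so those classes seem to need a further idea.

## References

Aggarwal, G., Fiat, A., Goldberg, A. V., Hartline, J. D., Immorlica, N., & Sudan, M. (2005). Derandomization of auctions. In *STOC*.

Daniely, A., Schapira, M., & Shahaf, G. (2015). Inapproximability of truthful mechanisms via generalizations of the VC dimension. In *STOC*.

Dobzinski, S., & Nisan, N. (2011). Limitations of VCG-based mechanisms. *Combinatorica*, 31(4), 379–396.

Dobzinski, S., Nisan, N., & Schapira, M. (2006). Truthful randomized mechanisms for combinatorial auctions. In *STOC*.

Dobzinski, S., Ron, S., & Vondrák, J. (2022). On the hardness of dominant strategy mechanism design. arXiv:2206.00334.

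Holzman, R., Kfir-Dahav, N., Monderer, D., & Tennenholtz, M. (2004). Bundling equilibrium in combinatorial auctions. *Games and Economic Behavior*, 47.

Nisan, N., & Ronen, A. (2007). Computationally feasible VCG mechanisms. *Journal of Artificial Intelligence Research*, 29, 19–47.

Nisan, N., & Segal, I. (2006). The communication requirements of efficient allocations and supporting prices. *Journal of Economic Theory*, 129.

Qiu, F. V. (2026). The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773.

Qiu, F. V., & Weinberg, S. M. (2024). Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. arXiv:2404.00831.

Ron, S., Thomas, C., Weinberg, S. M., & Zhang, Q. (2024). Communication separations for truthful auctions: Breaking the two-player barrier. arXiv:2409.08241.

Saks, M., & Yu, L. (2005). Weak monotonicity suffices for truthfulness on convex domains. In *EC*.
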